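\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\Susp}{Susp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\In}{In}

\begin{document}

\title[Bi-Lipschitz geometry of Alexandrov $3$-spaces]{On the bi-Lipschitz geometry of three-dimensional Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Galaz-Garc\'ia and Guijarro classified closed, positively curved Alexandrov $3$-spaces up to homeomorphism. We classify them up to bi-Lipschitz homeomorphism, with uniform constants: a closed Alexandrov $3$-space with curvature at least $1$ and volume at least $v$ is $L(v)$-bi-Lipschitz to a spherical space form or to the round suspension of $\RP^2$. The main step is to show that every Alexandrov $3$-space without boundary is locally bi-Lipschitz to $\RR^3$ or to $\RR^3/\{\pm1\}$, with constants controlled by lower bounds on curvature and volume. This also gives the bi-Lipschitz version of Perelman's stability theorem for closed spaces of dimension three. Along the way we prove that an Alexandrov space without boundary, of any dimension, is a Lipschitz manifold outside a closed set of codimension at least three.
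\end{abstract}
\maketitle

\section{Introduction and results}

The local topology of an Alexandrov space with a lower curvature bound has been understood since the work of Perelman \cite{Pe1,Pe2}. The homeomorphisms in that theory come with no Lipschitz bounds, so the classification theorems built on it say little about the metric. The purpose of this paper is to supply such bounds in dimension three. Throughout, Alexandrov spaces are complete, connected, finite-dimensional and \emph{without boundary}. The facts we need about them are listed at the end of this introduction.

Our starting point is a theorem of Galaz-Garc\'ia and Guijarro \cite[Theorem~1.1 and Corollary~2.2]{GG}, found independently by Harvey and Searle \cite{HS}: a closed, positively curved Alexandrov $3$-space is homeomorphic to the suspension $\Susp(\RP^2)$ if some space of directions is a projective plane, and to a spherical space form otherwise. Later work weakened the hypothesis. Deng, Galaz-Garc\'ia, Guijarro and Munn \cite{DGGM} treated Alexandrov spaces of positive Ricci curvature, and Deng and Pigati \cite{DP}, building on Bru\`e, Pigati and Semola \cite{BPS}, treated noncollapsed $\mathrm{RCD}$ spaces; see \cite{CMS} for nonnegative Ricci curvature. In positive curvature, all of these results identify the space up to homeomorphism. We strengthen the conclusion.

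\begin{thm}[Bi-Lipschitz classification in positive curvature]
\label{T:PC}
For every $v>0$ there is an $L=L(v)$ with the following property. Let $X$ be a closed three-dimensional Alexandrov space with $\curv X\geq1$ and $\vol X\geq v$.
\begin{enumerate}
\item If some space of directions of $X$ is homeomorphic to $\RP^2$, then $X$ is $L$-bi-Lipschitz homeomorphic to the spherical suspension of the projective plane of constant curvature $1$.
\item Otherwise, $X$ is $L$-bi-Lipschitz homeomorphic to a Riemannian manifold of constant curvature $1$.
\end{enumerate}
\end{thm}

The constant has to depend on $v$, as one sees by suspending small round projective planes.

The difficulty in Theorem~\ref{T:PC} is local. Burago, Gromov and Perelman \cite{BGP} constructed bi-Lipschitz charts at points whose tangent cone is almost Euclidean; see \cite{JL} for sharper constants and \cite{OA} for regular points of noncollapsed $\mathrm{RCD}$ spaces. These charts can miss a set of codimension two. Surfaces are well understood by work of Bonk and Lang \cite{BL} and of Burago \cite{Bu}. In dimension three, to our knowledge, it was not known that a bi-Lipschitz chart exists at every manifold point.

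\begin{thm}[Uniform charts in dimension three]
\label{T:CHART}
For every $v>0$ there is an $L=L(v)$ such that, if $X$ is a three-dimensional Alexandrov space with $\curv X\geq-1$ and $\vol B(p,1)\geq v$, then $B(p,1/L)$ is $L$-bi-Lipschitz homeomorphic to an open subset of $\RR^3$ or of $\RR^3/\{\pm1\}$.
\end{thm}

Perelman claimed that the homeomorphisms in his stability theorem can be chosen to be bi-Lipschitz, but no proof has been published; see the introductions of \cite{Ka,Al}. Mitsuishi and Yamaguchi \cite{MY} proved stability of the Lipschitz homotopy type, and Alattar \cite{Al} proved a Lipschitz version of Perelman's gluing theorem. We prove bi-Lipschitz stability for closed spaces of dimension three. Let $\cA(D,v)$ be the class of closed Alexandrov $3$-spaces with curvature at least $-1$, diameter at most $D$ and volume at least $v$.

\begin{thm}[Bi-Lipschitz stability in dimension three]
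\label{T:STAB}
\leavevmode
\begin{enumerate}
\item Every closed Alexandrov $3$-space is bi-Lipschitz homeomorphic to a smooth Riemannian orbifold with isolated singularities. Every homeomorphism between closed Alexandrov $3$-spaces is a uniform limit of bi-Lipschitz homeomorphisms.
\item There is an $L=L(D,v)$ such that any two homeomorphic spaces in $\cA(D,v)$ are $L$-bi-Lipschitz homeomorphic.
\item If $X_i\in\cA(D,v)$ converge to $X$ in the Gromov--Hausdorff sense, then for large $i$ there are $L^2$-bi-Lipschitz homeomorphisms $X\to X_i$ that are $\eps_i$-approximations, with $\eps_i\to0$.
\end{enumerate}
\end{thm}

The first half of the proof of Theorem~\ref{T:CHART} works in every dimension and gives the following result.

\begin{thm}[Singularities of codimension two]
\label{T:EDGE}
Let $X$ be an Alexandrov space of dimension $n\geq3$. If the tangent cone $T_pX$ splits off $\RR^{n-2}$, then $p$ has a neighborhood bi-Lipschitz homeomorphic to an open subset of $\RR^n$. In particular, $X$ is a Lipschitz manifold outside a closed set of Hausdorff dimension at most $n-3$.
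\end{thm}

The space $\RR^{n-3}\times(\RR^3/\{\pm1\})$ shows that the bound $n-3$ is optimal.

\begin{rem}
We make no claim about spaces with boundary, about general $\mathrm{RCD}$ spaces, or about stability in dimensions greater than three.
\end{rem}

We prove Theorem~\ref{T:EDGE} in Section~\ref{S:EDGE}. The chart consists of $n-2$ strainer coordinates and the differences of three further distance functions, and it is injective because the graph $K_{3,3}$ is not planar. Section~\ref{S:LIP} contains the Lipschitz topology that we need. In Section~\ref{S:CHART} we deal with the remaining points, by analyzing a counterexample of maximal volume density, and prove Theorem~\ref{T:CHART}. Theorems~\ref{T:STAB} and~\ref{T:PC}, and some corollaries, are proved in Section~\ref{S:GLOBAL}.

\subsection*{A summary of the Alexandrov geometry used}
General references are \cite{BBI,BGP}, and \cite{Pt1} for concave functions. We write $|xy|$ for distance, $B(x,r)$, $\bar B(x,r)$ and $S(x,r)$ for open balls, closed balls and metric spheres, and $aX$ for $X$ with distances multiplied by $a$. Subsets carry the restricted metric. The vertex of a cone is denoted by $o$, and $|u|=|ou|$. Let $V(x,r)$ be the volume of $B(x,r)$ divided by that of a Euclidean $r$-ball of the same dimension. Its limit as $r\to0$ is the \emph{density} at $x$; it equals the density of $T_xX$ at $o$.

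A \emph{convergent sequence} $(X_i,p_i)\to(X,p)$ always means pointed Gromov--Hausdorff convergence with $\curv X_i\geq-1$ and $\dim X_i=\dim X$. We fix approximations, so that convergence of points and maps makes sense.

\begin{enumerate}
\item[(A1)] A sequence of fixed dimension with $\curv X_i\geq-1$ and $\vol B(p_i,1)\geq v>0$ has a convergent subsequence. The limit has no boundary, and volumes of balls converge. The Bishop--Gromov inequality holds \cite{BBI,BGP,Ka}.
\item[(A2)] If $\curv X\geq0$ and $V(x,r)$ is independent of $r\in(0,\infty)$, then $X$ is a metric cone with vertex $x$ (see \cite{DG}, which applies by \cite{Pt2}).
\item[(A3)] In an Alexandrov surface, each space of directions is a circle of length at most $2\pi$. A surface with $\curv\geq0$ and quadratic area growth is homeomorphic to $\RR^2$. One with $\curv\geq1$ is homeomorphic to $\sphere^2$ or $\RP^2$.
\item[(A4)] \emph{Fibration theorem} \cite{Pe2}. If the distance from $x$ has no critical points in $\{z:a<|xz|<b\}$, then it is a trivial fiber bundle there. In particular, the pairs $(\bar B(x,r),S(x,r))$ with $a<r<b$ are mutually homeomorphic.
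\item[(A5)] \emph{Stability theorem} \cite{Pe1}, \cite[Section~7]{Ka}. Let $(X_i,p_i)\to(X,p)$, fix $r>0$ and let $i$ be large. Then $B(p_i,r)$ is homeomorphic to an open subset of $X$, and $X_i$ is homeomorphic to $X$ if $X$ is compact. If the distance from $p$ has no critical points near $S(p,r)$, then the pair $(\bar B(p_i,r),S(p_i,r))$ is homeomorphic to $(\bar B(p,r),S(p,r))$.
\end{enumerate}

\section{Charts near singularities of codimension two}
\label{S:EDGE}

Differences of distance functions have been used as coordinates on smooth manifolds; see for instance \cite{Iv}. We use them here at cone singularities of arbitrary angle.

Fix $n\geq3$ and $\alpha\in(0,2\pi]$. Let $C_\alpha$ be the cone over a circle of length $\alpha$, and let $C=\RR^{n-2}\times C_\alpha$. Choose unit vectors $e_1,e_2,e_3\in C_\alpha$ at mutual angles $\alpha/3$, and let $e_4,\dots,e_{2n-1}$ be the standard basis vectors of $\RR^{n-2}$ followed by their negatives. Put
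\[
\omega_{jk}=\angle(e_j,e_k),\qquad \sigma=1-\cos(\alpha/3)\in(0,\tfrac32],\qquad \mu=1-\cos\sigma\in(0,1).
\]

A \emph{ray system} on a nonnegatively curved Alexandrov space $Z$ is a family of concave $1$-Lipschitz functions $\beta_j$, indexed by a subset of $\{1,\dots,2n-1\}$, with the following property. For every $z\in Z$ and every $j$ there is a unit speed ray $\gamma$ from $z$, called a \emph{$j$-ray}, such that
\begin{equation}
\label{E:RAY}
\beta_j(\gamma(s))=\beta_j(z)-s,\qquad \beta_k(\gamma(s))\geq\beta_k(z)-s\cos\omega_{jk}
\end{equation}
for all $s\geq0$ and all $k\neq j$. This property survives adding constants, rescaling the metric and the functions by the same factor, and taking pointed limits.

\subsection{Ray systems on surfaces}
Let $\beta_1,\beta_2,\beta_3$ be a ray system on $Y$. Its \emph{cells} are the disjoint open sets
\[
W_j=\{\beta_j<\beta_k\text{ for both }k\neq j\}.
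\]
A \emph{blow-down} is a limit $(Y^\infty,\beta_j^\infty)$ of the pointed spaces $(s_m^{-1}Y,y)$ and the functions $(\beta_j-\beta_j(y))/s_m$, where $s_m\to\infty$. It does not depend on $y$. Let $\Pi$ be the plane $\RR^3/\RR(1,1,1)$ with the norm $\|[w]\|=\max_jw_j-\min_jw_j$, and let
\[
F=[\beta_1,\beta_2,\beta_3]:Y\to\Pi .
\]

\begin{lem}
\label{L:SURF}
Let $Y$ be a nonnegatively curved Alexandrov surface with quadratic area growth and a ray system $\beta_1,\beta_2,\beta_3$. If the three cells of some blow-down are connected, then $\|F(x)-F(y)\|\geq\mu|xy|$ for all $x,y\in Y$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We show that, for every $y\in Y$,
\begin{equation}
\label{E:INF}
\liminf_{z\to y}\frac{\|F(z)-F(y)\|}{|yz|}\geq\mu .
\end{equation}
Under blow-up at $y$, the concave functions $\beta_j$ converge to their differentials $b_j$. These are positively homogeneous and form a ray system on $T_yY$. It suffices to prove that $\|[b_1(u),b_2(u),b_3(u)]\|\geq\mu$ for each unit vector $u\in T_yY$.

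Let $\gamma$ be a $j$-ray from $u$, and let $\xi_j$ be a subsequential limit of $\gamma(s)/s$ as $s\to\infty$. Then $\xi_j$ is a unit vector, $b_j(\xi_j)=-1$, and $b_k(\xi_j)\geq\sigma-1$ for $k\neq j$. Since $b_k$ is $1$-Lipschitz,
\[
\angle(\xi_j,\xi_k)\geq|\xi_j\xi_k|\geq\sigma\qquad(j\neq k).
\]
The Lipschitz bound and \eqref{E:RAY} also give
\[
d(u,\gamma(s))-|\gamma(s)|\leq s+b_j(\gamma(s))=b_j(u)\leq d(u,s\xi_j)-s .
\]
By the law of cosines, both outer terms tend to $-\cos\angle(u,\xi_j)$ along the subsequence. Hence $b_j(u)=-\cos\angle(u,\xi_j)$.

The circle of directions at $y$ is the union of two arcs of equal length, at most $\pi$, starting at $u$. One of them contains two of the three directions, say $\xi_j$ and $\xi_k$. The angles $\angle(u,\xi_j),\angle(u,\xi_k)\in[0,\pi]$ then differ by at least $\sigma$, so their cosines differ by at least $1-\cos\sigma=\mu$. This proves \eqref{E:INF}.

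\smallskip
\noindent\textbf{Step 2.} We show that $F$ is injective. Suppose that $F(x)=F(y)$ with $x\neq y$. Adding constants does not affect blow-downs, so we may assume that $\beta_j(x)=0$ for all $j$. The three numbers $\beta_j(y)$ then coincide, and neither $x$ nor $y$ lies in a cell. Let $\gamma_j^x,\gamma_j^y$ be $j$-rays from $x$ and $y$. At time $s$ on either ray we have $\beta_k-\beta_j\geq\sigma s$ for $k\neq j$. Thus both rays lie in $W_j$, apart from their initial points.

They lie in the same component of $W_j$. Indeed, in the given blow-down the points $\gamma_j^x(s_m)$ and $\gamma_j^y(s_m)$ subconverge to points of the $j$-th cell. Join the limits by a path in that cell. Along this path $\beta_k^\infty-\beta_j^\infty\geq\eps$ for some $\eps>0$ and both $k\neq j$. Choose a finite chain on the path with steps shorter than $\eps/10$, approximate it in $s_m^{-1}Y$, and join consecutive points by shortest paths. For large $m$ this gives a path in $W_j$ from $\gamma_j^x(s_m)$ to $\gamma_j^y(s_m)$.

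Call this component $W_j'$. In the $2$-sphere $Y\cup\{\infty\}$, each of $x$, $y$, $\infty$ is an endpoint of a path that otherwise lies in $W'_j$. Take an arc from $x$ to $y$ with interior in $W_j'$, and an arc in $W_j'\cup\{\infty\}$ that runs from $\infty$ until it first meets that interior. Their union is a tripod with ends $x,y,\infty$. The cells are disjoint, so the three tripods meet only at their ends. They form an embedded $K_{3,3}$ in the sphere, which is impossible.

\smallskip
\noindent\textbf{Step 3.} By invariance of domain, $F$ is a homeomorphism onto an open subset of $\Pi$. By \eqref{E:INF}, the pointwise Lipschitz constant of $F^{-1}$ is at most $1/\mu$ everywhere, so $F^{-1}$ is $(1/\mu)$-Lipschitz on every segment contained in $F(Y)$. Since $Y$ is complete, a segment that starts in $F(Y)$ cannot have a first point outside $F(Y)$. Hence $F(Y)=\Pi$, and the lemma follows.
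\end{proof}

\subsection{Construction of the charts}

\begin{lem}
\label{L:SPLIT}
If $Z$ carries a ray system $\beta_1,\dots,\beta_{2n-1}$, then $Z$ splits isometrically as $\RR^{n-2}\times Y$. The functions $\beta_4,\dots,\beta_{n+1}$ are Cartesian coordinates on the first factor, and $\beta_1,\beta_2,\beta_3$ are pulled back from a ray system on $Y$.
\end{lem}

\begin{proof}
Let $j,k\geq4$ with $e_j=-e_k$. By \eqref{E:RAY}, the functions $\beta_j$ and $\beta_k$ have opposite unit slopes along the union of a $j$-ray and a $k$-ray from one point. This union is therefore a line, and $Z=\RR\times Z'$ by the splitting theorem. A $1$-Lipschitz function with unit slope along the line is squeezed between the two Busemann functions. So, up to constants, $\beta_j=t$ and $\beta_k=-t$, where $t$ is the coordinate on $\RR$.

For $l\neq j,k$ we have $\omega_{lj}=\omega_{lk}=\pi/2$, so \eqref{E:RAY} shows that $t$ is constant along $l$-rays. If $z$ and $z'$ have the same projection to $Z'$, an $l$-ray from $z$ gives
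\[
\beta_l(z')\leq\beta_l(z)-s+\sqrt{s^2+|zz'|^2}.
\]
Letting $s\to\infty$ and exchanging $z$ and $z'$, we see that $\beta_l$ is independent of $t$. The remaining functions thus form a ray system on $Z'$, and we repeat the argument.
\end{proof}

\begin{prop}
\label{P:EDGE}
Let $(X_i,p_i)\to(\RR^{n-2}\times C_\alpha,o)$, with $\curv X_i\geq-\kappa_i$ and $\kappa_i\to0$. Then, for large $i$, the ball $B(p_i,1)$ is $L(n,\alpha)$-bi-Lipschitz homeomorphic to an open subset of $\RR^n$.
\end{prop}

\begin{proof}
We may take $\kappa_i>0$. Choose $R_i\to\infty$ so slowly that $\kappa_iR_i^2\to0$ and that the error of the approximations on the balls of radius $10R_i$ tends to zero. Let $a_j^i\in X_i$ correspond to $R_ie_j\in C$, and put
\[
\beta_j^i(z)=|a_j^iz|-|a_j^ip_i|,\qquad
\Phi_i=\big(\beta_4^i,\dots,\beta_{n+1}^i,[\beta_1^i,\beta_2^i,\beta_3^i]\big):X_i\to\RR^{n-2}\times\Pi .
\]
We give the target the sum of the two norms. The maps $\Phi_i$ are $n$-Lipschitz.

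Let $x_i\in B(p_i,2)$ and $0<\ell_i\leq1$. By (A1), the spaces $(\ell_i^{-1}X_i,x_i)$ subconverge to an $n$-dimensional nonnegatively curved space $Z$ with Euclidean volume growth. The functions $(\beta_j^i-\beta_j^i(x_i))/\ell_i$ subconverge to $1$-Lipschitz functions $\beta_j$. These are concave, since $R_i\to\infty$ and $\kappa_i\to0$. If $|p_iz_i|$ is bounded, then the comparison angle $\tilde\angle a_j^iz_ia_k^i$ tends to $\omega_{jk}$. Along a shortest path $\gamma_i$ from $z_i$ to $a_j^i$, triangle comparison and the convexity of distance functions in the model plane give
\[
\beta_k^i(\gamma_i(s))\geq\beta_k^i(z_i)-s\cos\tilde\angle a_j^iz_ia_k^i .
\]
Hence the $\beta_j$ form a ray system on $Z$. By Lemma~\ref{L:SPLIT}, $Z=\RR^{n-2}\times Y$, where $Y$ is a surface with quadratic area growth, and the rescaled maps $\Phi_i$ converge to $\Phi(t,y)=(t,F(y))$. If some blow-down of $Y$ has connected cells, then Lemma~\ref{L:SURF} gives
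\begin{equation}
\label{E:LOW}
\|\Phi(z)-\Phi(z')\|\geq\mu|zz'|\qquad\text{for all }z,z'\in Z.
\end{equation}

First take $x_i=p_i$ and $\ell_i=1$. Then $Y=C_\alpha$ and $\beta_j(u)=-|u|\cos\angle(u,e_j)$ for $j\leq3$. This system is its own blow-down, and its cells are open sectors, so \eqref{E:LOW} holds. Call a pair of distinct points $x,y\in X_i$ \emph{pinched} if
\[
\|\Phi_i(x)-\Phi_i(y)\|\leq\tfrac{\mu}{2}|xy|,
\]
and call $|xy|$ its length. We have shown that all pinched pairs in $B(p_i,2)$ have length at most $\eps_i$, for some positive $\eps_i\to0$.

Suppose that $B(p_i,1)$ contains a pinched pair $(x,y)$ for infinitely many $i$. If $B(x,\eps_i^{-1/2}|xy|)$ contains a pinched pair of length at least $2|xy|$, replace $(x,y)$ by that pair, and repeat. While the pairs remain in $B(p_i,2)$, their lengths add up to at most $2\eps_i$, so the next pair lies in $B(p_i,1+2\eps_i^{1/2})$. For large $i$ the process therefore stays in $B(p_i,2)$ and stops. We obtain a pinched pair $(x_i,y_i)$ of length $\ell_i\leq\eps_i$ such that $B(x_i,\eps_i^{-1/2}\ell_i)$ contains no pinched pair of length at least $2\ell_i$.

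Pass to the limit $Z=\RR^{n-2}\times Y$ determined by these $x_i$ and $\ell_i$. There
\[
\|F(y)-F(y')\|\geq\tfrac\mu2|yy'|\qquad\text{whenever }|yy'|>2 .
\]
So, in any blow-down, $F^\infty:Y^\infty\to\Pi$ is a bi-Lipschitz embedding. Its image is closed by completeness and open by invariance of domain, so it is a homeomorphism onto $\Pi$. The cells of $Y^\infty$ are preimages of convex subsets of $\Pi$, and hence are connected. Thus \eqref{E:LOW} holds on $Z$. But $(x_i,y_i)$ subconverges to a pair at distance $1$ whose images are at distance at most $\mu/2$, a contradiction.

For large $i$, then, $B(p_i,1)$ contains no pinched pair, and $\Phi_i$ is uniformly bi-Lipschitz on it. This ball is a topological $n$-manifold by (A5), so its image is open.
\end{proof}

\subsection{Proof of Theorem~\ref{T:EDGE}}
The cone $T_pX$ has the form $\RR^{n-2}\times C_\alpha$, and Proposition~\ref{P:EDGE} applies to $X_i=iX$. The set of points that have a bi-Lipschitz chart is open. Its complement consists of points whose tangent cones do not split off $\RR^{n-2}$, and these form a set of Hausdorff dimension at most $n-3$ by \cite[Section~10]{BGP}. \hfill$\square$

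\section{Lipschitz $3$-orbifolds}
\label{S:LIP}

A \emph{model cone} $K$ is either $\RR^3$ or $\RR^3/\{\pm1\}$. In $K$ we write $B_r=B(o,r)$, $S_r=S(o,r)$, $A(a,b)=\{a<|u|<b\}$ and $A[a,b]=\{a\leq|u|\leq b\}$. A \emph{Lipschitz $3$-orbifold} will mean a separable metric space covered by open sets that are bi-Lipschitz homeomorphic to open subsets of model cones. Its non-manifold points are called \emph{singular}; they form a closed discrete set.

We use two theorems of Sullivan \cite{Su}, in the relative and quantitative forms given by Tukia and V\"ais\"al\"a.

\begin{enumerate}
\item[(L1)] \emph{Approximation} (\cite[Section~4]{TV}; see also \cite{Tu}). Let $f$ be a homeomorphism between Lipschitz $3$-manifolds without boundary that is locally bi-Lipschitz near a closed set $P$, and let $\eps>0$. Then there is a locally bi-Lipschitz homeomorphism that is $\eps$-close to $f$ and equals $f$ on $P$.
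\item[(L2)] \emph{Deformation} (\cite[Section~3]{TV}; see also \cite{Lu}). Let $N\subset\RR^3$ be open, let $N'\subset N$ be compact and let $L\geq1$. There are $\delta>0$ and $L'$ such that every $L$-bi-Lipschitz embedding $N\to\RR^3$ that is $\delta$-close to the inclusion agrees on $N'$ with an $L'$-bi-Lipschitz homeomorphism of $\RR^3$ equal to the identity outside $N$.
\end{enumerate}

We also need some classical topology.

\begin{enumerate}
\item[(T)] Let $\Sigma\subset K\setminus\{o\}$ be a bicollared surface, homeomorphic to $S_1$, that separates $o$ from infinity and misses $S_r$. Then the closed region between $\Sigma$ and $S_r$ is homeomorphic to $S_1\times[0,1]$. Every homeomorphism of $\sphere^2$ is isotopic to the identity or to a fixed reflection, and every homeomorphism of $\RP^2$ is isotopic to the identity.
\end{enumerate}

For $K=\RR^3$ the first assertion is the three-dimensional annulus theorem; see \cite{Mo}. In the other case $\Sigma$ lifts to a sphere in $\RR^3$, so the region is the quotient of $\sphere^2\times[0,1]$ by a free involution preserving each boundary component. Such a quotient is $\RP^2\times[0,1]$ by Livesay's theorem \cite{Li}. For the isotopies see \cite{Ep}.

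\begin{lem}
\label{L:APPROX}
Statement \textup{(L1)} holds for Lipschitz $3$-orbifolds with finitely many singular points, provided that $P$ contains no singular point.
\end{lem}

\begin{proof}
The homeomorphism $f$ preserves singular points. In charts around such a point and its image, $f$ is an open embedding of a neighborhood of $o\in\RR^3/\{\pm1\}$ that fixes $o$. Choose a small $r$, and then $r'<r$ with $\bar B_{r'}\subset f(B_r)$. By (T) we can redefine $f$ inside $B_r$, keeping its image and its boundary values, so that it is the identity on $\bar B_{r'}$. For small $r$ this moves $f$ by less than $\eps/2$ and does not change it near $P$. Do this at each singular point. Then apply (L1) to the complement of the singular points, adding the punctured balls $\bar B_{r'/2}\setminus\{o\}$ to $P$.
\end{proof}

\begin{lem}
\label{L:SHELL}
Let $e:A(0.8a,1.2a)\to K$ be an embedding such that $\big||e(u)|-|u|\big|\leq a/100$ for all $u$.
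\begin{enumerate}
\item For $0.9a\leq b\leq1.1a$, the components of $K\setminus e(S_b)$ are
\[
B_{b-a/50}\cup e(A(0.8a,b))\quad\text{and}\quad A(b+a/50,\infty)\cup e(A(b,1.2a)).
\]
\item Some homeomorphism $H$ of $K$ equals $e$ on $A[0.9a,1.1a]$ and agrees outside $A(0.75a,1.25a)$ with an isometry fixing $o$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $e$ is open by invariance of domain. Its image meets the connected set $A[0.85a,1.15a]$ in a nonempty open and closed subset, and so contains it. The two sets in (1) therefore cover $K\setminus e(S_b)$. They are open, connected and disjoint, which proves (1).

By (1), $e$ maps $A[0.9a,1.1a]$ onto the closed region between $e(S_{0.9a})$ and $e(S_{1.1a})$. Apply (T) between $S_{0.75a}$ and $e(S_{0.9a})$, and between $e(S_{1.1a})$ and $S_{1.25a}$. This extends $e|_{A[0.9a,1.1a]}$ to a homeomorphism of $K$ which, on each component of $K\setminus A(0.75a,1.25a)$, is the identity or (when $K=\RR^3$) the fixed reflection. In $\RR^3$, orientation forces the same choice on both components.
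\end{proof}

The last lemma of this section follows the scheme of Perelman's gluing theorem \cite[Section~4]{Ka}; compare the Lipschitz versions in \cite{Al}. We include a proof because we need uniform constants.

If $f$ is an $L$-bi-Lipschitz open embedding into a length space, defined near a compact ball $\bar B(x,r)$, then
\begin{equation}
\label{E:BALL}
f(B(x,r))\supset B(f(x),r/L).
\end{equation}
Indeed, the ball on the right is connected and meets $f(B(x,r))$ in an open and closed subset. It follows that limits of $L$-bi-Lipschitz open embeddings between open subsets of Alexandrov spaces are again open.

Given a convergent sequence $Y_i\to Y$, a \emph{lift} over an open set $U\subset Y$ is a sequence of uniformly bi-Lipschitz open embeddings $U\to Y_i$, defined for large $i$, that converges uniformly to the inclusion. For a point $p$ of an Alexandrov $3$-space $X$, let $\lambda(X,p)\in[1,\infty]$ be the infimum of those $L\geq1$ for which $B(p,1/L)$ has an $L$-bi-Lipschitz open embedding into a model cone. Since model cones are scale invariant,
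\begin{equation}
\label{E:SCALE}
\lambda(aX,p)\leq\lambda(X,p)\leq a\,\lambda(aX,p)\qquad(a\geq1).
\end{equation}

\begin{lem}
\label{L:LIFT}
Let $Y_i\to Y$ be a convergent sequence of Alexandrov $3$-spaces. Let $\Omega\subset Y$ be open, and suppose that each $z\in\Omega$ is a limit of points $z_i\in Y_i$ with $\lambda(Y_i,z_i)$ bounded.
\begin{enumerate}
\item The set $\Omega$ is a Lipschitz $3$-orbifold.
\item Let $P\subset Q\subset\Omega$ be compact, where $P$ contains no singular point and may be empty, and let $\phi_i$ be a lift over a neighborhood of $P$. After passing to a subsequence, there is a lift over a neighborhood of $Q$ that equals $\phi_i$ on $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z\in\Omega$, and let $u_i$ be $L$-bi-Lipschitz open embeddings of $B(z_i,1/L)$ into model cones. If $|u_i(z_i)|\geq2$, the image lies in a ball isometric to a Euclidean unit ball, and we may use that ball in $\RR^3$ as the target. So we may assume, along a subsequence, that the model cone is fixed and that $u_i(z_i)$ converges to a point $w$. By \eqref{E:BALL}, the maps $u_i^{-1}$ are defined on $B(w,1/(4L^2))$ for large $i$. They subconverge there to a bi-Lipschitz open embedding $e$ with $e(w)=z$. This proves (1). Moreover, $u_i^{-1}\circ e^{-1}$ is a lift over a neighborhood of $z$.

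To use these lifts simultaneously, fix $L$ and let $\Omega_L$ be the set of $z\in\Omega$ that are limits of points $z_i$ with $\limsup\lambda(Y_i,z_i)<L$. The construction gives lifts over balls of a radius depending only on $L$, and works within any given subsequence. Countably many such balls cover $\bigcup_{L\in\mathbb N}\Omega_L=\Omega$. A diagonal argument therefore gives one subsequence along which every point of $\Omega$ has a neighborhood with a lift.

For (2), first add to $P$ small disjoint compact neighborhoods of the finitely many singular points of $Q$, together with their lifts. The rest of $Q$ is covered by finitely many compact sets $P'$, each lying in an open set $U'$ that has a lift $\chi_i$ and is bi-Lipschitz to an open subset of $\RR^3$. It suffices to extend the lift from $P$ to $P\cup P'$, and then to repeat.

Let $N$ be an open neighborhood of $P\cap P'$ that is relatively compact in the domains of both lifts, and let $N'\subset N$ be a compact neighborhood of $P\cap P'$. By \eqref{E:BALL}, the map $k_i=\chi_i^{-1}\circ\phi_i$ is defined on $N$ for large $i$. These maps are uniformly bi-Lipschitz and converge to the inclusion. By (L2), there are uniformly bi-Lipschitz homeomorphisms $\hat k_i$ of $U'$ that equal $k_i$ on $N'$ and the identity outside $N$. They subconverge to a bi-Lipschitz homeomorphism $\hat k$ that is the identity on $N'$ and outside $N$. Hence
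\[
\chi_i'=\chi_i\circ\hat k_i\circ\hat k^{-1}
\]
is a lift over $U'$ that equals $\phi_i$ on $N'$.

Choose open neighborhoods of $P$ and $P'$ whose intersection lies in $N'$. On their union, $\phi_i$ and $\chi'_i$ define open maps that converge to the inclusion. Restrict these to a relatively compact neighborhood of $P\cup P'$. Pairs of points closer than a Lebesgue number lie in one of the two open sets, and the distances of all other pairs change by $o(1)$. So the restrictions are uniformly bi-Lipschitz.
\end{proof}

\section{Uniform charts on Alexandrov $3$-spaces}
\label{S:CHART}

All spaces in this section have dimension three. Call a convergent sequence $(X_i,p_i)\to(X,p)$ \emph{bad} if $\lambda(X_i,p_i)\to\infty$, where infinite values are allowed. Its \emph{density} is the density of $X$ at $p$. By (A1), Theorem~\ref{T:CHART} says that there are no bad sequences. We will cut a ball into almost conical annuli and a core of higher density. This use of volume pinching is familiar from the finiteness theorems of Anderson and Cheeger \cite{AC} and of Cheeger and Naber \cite{CN}.

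\subsection{Almost conical annuli}

\begin{lem}
\label{L:BAD}
If $(X_i,p_i)\to(X,p)$ is bad, then $T_pX$ contains no line. If bad sequences exist, then there is one of maximal density whose limit is a cone, based at its vertex, and whose lower curvature bounds tend to zero.
\end{lem}

\begin{proof}
By \eqref{E:SCALE}, if $a_i\to\infty$ slowly enough, then $(a_iX_i,p_i)$ is a bad sequence converging to $(T_pX,o)$. It has the same density, and its lower curvature bounds tend to zero. If $T_pX$ contained a line, it would be isometric to some $\RR\times C_\alpha$, contradicting Proposition~\ref{P:EDGE}.

Let $\theta>0$ be the supremum of the densities of bad sequences. Take bad sequences of the form just obtained, with limit cones $C^m$ whose densities tend to $\theta$. By (A1), these cones subconverge to a cone of density $\theta$. From the $m$-th sequence choose a term that is $(1/m)$-close to $C^m$ and has $\curv\geq-1/m$ and $\lambda\geq m$. These terms give the required sequence.
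\end{proof}

\begin{lem}
\label{L:NECK}
Let $\theta>0$. The following holds for all sufficiently small $\eta>0$. Suppose that $\curv X\geq-\eta$ and that $|V(x,r)-\theta|\leq2\eta$ for $\eta\leq r\leq1/\eta$. If $|xz|=1$, then $\lambda(X,z)\leq1/\eta$, and there is a point $w$ with $|zw|\leq1$ and $|xw|\geq1.8$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $(X_m,x_m,z_m)$ with $\eta_m\to0$. They subconverge to some $(X,x,z)$, and $X$ is a cone with vertex $x$ by (A2). Points $w_m$ converging to $1.9z$ satisfy the last assertion for large $m$. Hence $\lambda(X_m,z_m)\to\infty$. This contradicts Lemma~\ref{L:BAD}, since $z$ is an interior point of a radial geodesic and so $T_zX$ contains a line.
\end{proof}

\subsection{Blocks and collars}
Fix a model cone $K$ and numbers $v>0$ and $L\geq1$. A \emph{block} is a pointed Alexandrov $3$-space $(Y,y)$ with $\curv Y\geq-1/144$ and $\vol B(y,1)\geq v$ such that:
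\begin{enumerate}
\item[(B1)] if $1<|yz|<12$, then there is a $w$ with $|zw|\leq|yz|$ and $|yw|\geq1.8|yz|$;
\item[(B2)] for $1<r<12$, the pair $(\bar B(y,r),S(y,r))$ is homeomorphic to the pair $(\bar B_1,S_1)$ in $K$;
\item[(B3)] if $1<|yz|<12$, then $\lambda(Y,z)\leq L$.
\end{enumerate}
A block is \emph{full} if $\lambda(Y,z)\leq L$ for all $z\in B(y,12)$.

Since $\cosh^2t<\cosh(1.8t)$ for $0<t\leq1$, the comparison angle $\tilde\angle yzw$ in (B1) is obtuse. So $z$ is not critical for the distance from $y$. Every sequence of blocks has a convergent subsequence. The limit satisfies (B1), and then (B2) by (A5). In a block, or in a limit of blocks, (B2) and (A4) give a homeomorphism
\begin{equation}
\label{E:H}
h:\bar B_{11}\to\bar B(y,11)\quad\text{with}\quad h(S_r)=S(y,r)\text{ for }2\leq r\leq11 .
\end{equation}

For $a\in\{4,8\}$, an \emph{$M$-collar of radius $a$} in such a space is an $M$-bi-Lipschitz embedding $c:A(0.8a,1.2a)\to Y$ with
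\[
\big|\,d(y,c(u))-|u|\,\big|\leq a/100\qquad\text{for all }u.
\]
Lemma~\ref{L:SHELL} applies to $h^{-1}\circ c$. Thus $c$ is open, and
\[
\In(c)=B(y,0.98a)\cup c(A(0.8a,a))
\]
is a component of $Y\setminus c(S_a)$, with boundary $c(S_a)$. If $\tau$ is an isometry of $K$ fixing $o$, then $c\circ\tau$ is also an $M$-collar, and $\In(c\circ\tau)=\In(c)$.

\begin{lem}
\label{L:BLOCK}
There are $M\leq M'$, depending only on $K$, $v$ and $L$, such that the following hold in every block $(Y,y)$.
\begin{enumerate}
\item There is an $M$-collar of radius $8$.
\item Let $c$ and $c'$ be $M$-collars of radii $8$ and $4$. Then there are an isometry $\tau$ of $K$ fixing $o$ and an $M'$-bi-Lipschitz open embedding $g:A(3,10)\to Y$ that equals $c$ on $A[7.5,8.5]$ and $c'\circ\tau$ on $A[3.8,4.2]$.
\item If the block is full and $c$ is an $M$-collar of radius $8$, then there is an $M'$-bi-Lipschitz open embedding $g:B_{10}\to Y$ that equals $c$ on $A[7.5,8.5]$.
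\end{enumerate}
Moreover, $g(A(4,8))=\In(c)\setminus\overline{\In(c')}$ in \textup{(2)}, and $g(B_8)=\In(c)$ in \textup{(3)}.
\end{lem}

\begin{proof}
In each case we suppose that the assertion fails, with the constant in question equal to $i$, in a block $(Y_i,y_i)$. We pass to a limit $(Y,y)$ and take $h$ as in \eqref{E:H}. Lemma~\ref{L:LIFT} applies to $\Omega=h(A(2,11))$, and to $\Omega=h(B_{11})$ if the blocks are full. Note that a locally bi-Lipschitz embedding is bi-Lipschitz on compact sets.

(1) By Lemma~\ref{L:APPROX}, there is a locally bi-Lipschitz homeomorphism $f:A(2,11)\to\Omega$ within $1/100$ of $h$. Let $\psi_i$ be a lift over a neighborhood of $f(A[6,10])$. For large $i$, the maps $\psi_i\circ f$ restrict to collars of radius $8$ with a constant independent of $i$. This is a contradiction, and $M$ is now fixed.

(2) The given collars $c_i,c_i'$ subconverge to $M$-collars $c,c'$ in $Y$, whose images are a positive distance apart. The maps $c_i\circ c^{-1}$ and $c'_i\circ(c')^{-1}$ together form a lift $\phi_i$ over the union of these images. Apply Lemma~\ref{L:SHELL}(2) to $h^{-1}\circ c$ and $h^{-1}\circ c'$. We get homeomorphisms $H$ and $H'$ of $K$ that equal isometries $\tau_1$ and $\tau_2$ outside $A(6,10)$ and $A(3,5)$, respectively. Put $\tau=\tau_2^{-1}\tau_1$. The map given by $hH$ for $|u|\geq5.5$ and by $hH'\tau$ for $|u|\leq5.5$ is a homeomorphism $A(2,11)\to\Omega$. It equals $c$ on $A[7.2,8.8]$ and $c'\tau$ on $A[3.6,4.4]$.

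By Lemma~\ref{L:APPROX}, there is a locally bi-Lipschitz homeomorphism $f:A(2,11)\to\Omega$ with the same values on $E=A[7.5,8.5]\cup A[3.8,4.2]$. Lemma~\ref{L:LIFT} gives a lift $\psi_i$ over a neighborhood of $f(A[3,10])$ that equals $\phi_i$ on $f(E)$. The maps $\psi_i\circ f$ are uniformly bi-Lipschitz open embeddings of $A(3,10)$, and they equal $c_i$ and $c_i'\tau$ on the two parts of $E$. This is a contradiction.

(3) Argue as in (2), with the homeomorphism $hH:B_{11}\to\Omega$, the set $E=A[7.5,8.5]$, and a lift over a neighborhood of $f(\bar B_{10})$.

It remains to identify the images. In (2), the set $g(A(4,8))$ is connected, and is open and closed in $Y\setminus(c(S_8)\cup c'(S_4))$. The same is true of $\In(c)\setminus\overline{\In(c')}$, which by Lemma~\ref{L:SHELL}(1) is the union of the overlapping connected sets $c'(A(4,4.8))$, $h(A(4.08,7.84))$ and $c(A(6.4,8))$. Both sets contain $c(A(7.5,8))$, so they coincide. Likewise, in (3), $g(B_8)$ and $\In(c)$ are the same component of $Y\setminus c(S_8)$.
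\end{proof}

\subsection{Proof of Theorem~\ref{T:CHART}}
Suppose that bad sequences exist. By Lemma~\ref{L:BAD}, there is a bad sequence $(X_i,p_i)\to(C,o)$ of maximal density $\theta$, where $C$ is a cone containing no line and $\curv X_i\geq-\kappa_i$ with $\kappa_i\to0$. By (A3), there are a model cone $K$ and a homeomorphism $K\to C$ preserving the distance to the vertex.

\smallskip
\noindent\textbf{Step 1: a density gap.}
Every $z\in C\setminus\{o\}$ has density greater than $\theta$. Indeed, $V(z,r)$ is nonincreasing and tends to $\theta$ as $r\to\infty$. If it were constant, then by (A2) $C$ would be isometric to $T_zC$, which contains a line. The density on $C$ is lower semicontinuous and invariant under dilations, and $S(o,1)$ is compact. So we can fix $\eta>0$ such that Lemma~\ref{L:NECK} applies and every point of $C\setminus\{o\}$ has density greater than $\theta+\eta$.

\smallskip
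\noindent\textbf{Step 2: center and scale.}
Let $V_i(x,r)$ be the volume of $B(x,r)\subset X_i$ divided by that of an $r$-ball in the model space of curvature $-\kappa_i$. It is continuous, and nonincreasing in $r$. For bounded $r$, the ratio $V_i/V$ tends to $1$ uniformly. The function
\[
r_i(x)=\sup\big(\{0\}\cup\{r\in(0,1]:V_i(x,r)>\theta+\eta\}\big)
\]
is lower semicontinuous. Let $x_i$ minimize it on $\bar B(p_i,1)$, and put $\rho_i=r_i(x_i)/\eta$. Since $V_i(p_i,r)\to\theta$ for each $r>0$, we have $\rho_i\to0$. Also $x_i\to o$, because by Step~1 any other subsequential limit would keep $r_i(x_i)$ away from zero. After passing to a subsequence, either all $\rho_i$ vanish or all are positive.

For $\eta\rho_i<r\leq12/\eta$ we have
\[
\theta-o(1)\leq V_i(x_i,12/\eta)\leq V_i(x_i,r)\leq\theta+\eta .
\]
So, for large $i$, Lemma~\ref{L:NECK} applies to $(s^{-1}X_i,x_i)$ for every $s\in(\rho_i,12]$.

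Suppose now that $\rho_i>0$, and let $z_i\in\bar B(x_i,\rho_i)$. For large $i$, the choice of $x_i$ gives $V_i(z_i,\eta\rho_i)\geq\theta+\eta$. Hence $(\rho_i^{-1}X_i,z_i)$ does not collapse, and each of its convergent subsequences has density at least $\theta+\eta$. By the maximality of $\theta$, none of them is bad.

Together, these two observations give an $L_0$ such that, for large $i$,
\begin{equation}
\label{E:ALL}
\lambda(s^{-1}X_i,z)\leq L_0\qquad\text{whenever }s=\max\{\rho_i,|x_iz|\}\in(0,12].
\end{equation}

\smallskip
\noindent\textbf{Step 3: the blocks.}
Fix a large $i$. Let $m$ be the largest integer with $2^{-m}\geq\rho_i$, and let $m=\infty$ if $\rho_i=0$. We claim that, for each integer $k$ with $0\leq k\leq m$, the space $Y_k=(2^kX_i,x_i)$ is a block with parameters $K$, $v=\theta$ and $L=2L_0$.

The curvature bound is clear, and the volume bound follows from Bishop--Gromov. Condition (B1) follows from Lemma~\ref{L:NECK}. In particular, the distance from $x_i$ has no critical points in $\{\rho_i<|x_iz|<12\}$. By (A5), the pair $(\bar B(x_i,1),S(x_i,1))$ is homeomorphic to $(\bar B_1,S_1)$, so (A4) gives (B2). Condition (B3) follows from \eqref{E:ALL} and \eqref{E:SCALE}.

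If $m<\infty$, then $Y_m$ is full. Indeed, for $|x_iz|\leq2^{-m}$ the number $s$ in \eqref{E:ALL} lies between $2^{-m-1}$ and $2^{-m}$, so $\lambda(2^mX_i,z)\leq2L_0$ by \eqref{E:SCALE}.

\smallskip
\noindent\textbf{Step 4: the chart.}
Let $M$ and $M'$ be given by Lemma~\ref{L:BLOCK}. They do not depend on $i$ or $k$. Choose an $M$-collar of radius $8$ in each $Y_k$. After rescaling its domain and target, we regard it as a map
\[
c_k:A(0.8a_k,1.2a_k)\to X_i,\qquad a_k=8\cdot2^{-k}.
\]
At the scale of $Y_k$, the map $c_{k+1}$ is an $M$-collar of radius $4$. Apply Lemma~\ref{L:BLOCK}(2) in $Y_k$ for $0\leq k<m$, in increasing order, replacing $c_{k+1}$ by $c_{k+1}\circ\tau$ before the next step. These replacements do not change $M$. After rescaling, we get $M'$-bi-Lipschitz embeddings $g_k$ that agree with $c_k$ near $S_{a_k}$, agree with $c_{k+1}$ near $S_{a_{k+1}}$, and map $A(a_{k+1},a_k)$ onto $\In(c_k)\setminus\overline{\In(c_{k+1})}$.

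Define $G=g_k$ on $A[a_{k+1},a_k]$. If $m<\infty$, define $G$ on $B_{a_m}$ by Lemma~\ref{L:BLOCK}(3). If $m=\infty$, put $G(o)=x_i$; in this case the sets $\In(c_k)$ form a neighborhood basis at $x_i$. In both cases
\[
G:B_8\to\In(c_0)\supset B(x_i,7)
\]
is a homeomorphism that is locally $M'$-bi-Lipschitz, except possibly at $o$. Hence $G$ and $G^{-1}$ increase the length of a shortest path by a factor of at most $M'$; by continuity, one exceptional point does not matter. The ball $B_8$ is convex, and shortest paths between points of $B(x_i,3)$ stay in $B(x_i,7)$. So $G^{-1}$ is an $M'$-bi-Lipschitz open embedding on $B(x_i,3)$, which contains $B(p_i,1)$.

Thus $\lambda(X_i,p_i)\leq M'$ for all large $i$. This contradicts the assumption that the sequence is bad. \hfill$\square$

\section{Stability and positive curvature}
\label{S:GLOBAL}

\subsection{Proof of Theorem~\ref{T:STAB}}
(1) By Theorem~\ref{T:CHART}, a closed Alexandrov $3$-space $X$ is a compact Lipschitz $3$-orbifold. Lemma~\ref{L:APPROX} then gives the assertion about homeomorphisms. As in \cite{GG}, $X$ is obtained from a compact $3$-manifold by coning off boundary components homeomorphic to $\RP^2$. Smoothing this manifold and attaching the standard cones produces a smooth orbifold homeomorphic to $X$. Give it any Riemannian metric and apply Lemma~\ref{L:APPROX} again.

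(2) Suppose that $X_i,X_i'\in\cA(D,v)$ are homeomorphic but not $i$-bi-Lipschitz homeomorphic. Pass to limits $X,X'\in\cA(D,v)$. By Theorem~\ref{T:CHART} and Bishop--Gromov, $\lambda$ is uniformly bounded on $\cA(D,v)$. Lemma~\ref{L:LIFT}, with $P=\emptyset$ and $Q=\Omega=X$, gives uniformly bi-Lipschitz open embeddings $X\to X_i$ along a subsequence. They are onto, since $X$ is compact and $X_i$ is connected. The same holds for $X'$ and $X_i'$. Thus $X$ and $X'$ are homeomorphic, and hence bi-Lipschitz homeomorphic by (1). Composing, we get uniformly bi-Lipschitz homeomorphisms $X_i\to X_i'$, a contradiction.

(3) By (A5) and (2), there are $L$-bi-Lipschitz homeomorphisms $f_i:X\to X_i$ for large $i$. Every subsequence has a further subsequence along which $f_i$ converges to an $L$-bi-Lipschitz homeomorphism $f$ of $X$. Along it, the $L^2$-bi-Lipschitz homeomorphisms $f_i\circ f^{-1}$ converge to the identity. Hence the uniform distance from the given approximations to the set of $L^2$-bi-Lipschitz homeomorphisms $X\to X_i$ tends to zero. \hfill$\square$

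\subsection{Proof of Theorem~\ref{T:PC}}
The space $X$ has diameter at most $\pi$. In case (1), it is homeomorphic to $\Susp(\RP^2)$ by \cite[Theorem~1.1]{GG}, and the round suspension has diameter $\pi$ and volume $\pi^2$. In case (2), $X$ is a manifold, so by \cite[Corollary~2.2]{GG} it is homeomorphic to a space form $\sphere^3/\Gamma$. Volume comparison on the universal cover of $X$ gives $|\Gamma|\vol X\leq2\pi^2$, and so $\vol(\sphere^3/\Gamma)\geq v$. In both cases, $X$ and its model belong to $\cA(\pi,\min\{v,\pi^2\})$, and Theorem~\ref{T:STAB}(2) applies. \hfill$\square$

\subsection{Corollaries}
We close with three further consequences.

\begin{cor}
\label{C:FIN}
Given $D$ and $v$, there are an $L$ and finitely many closed Riemannian $3$-orbifolds such that every space in $\cA(D,v)$ is $L$-bi-Lipschitz homeomorphic to one of them.
\end{cor}

\begin{cor}
\label{C:CONE}
Every point $p$ of an Alexandrov $3$-space $X$ has an open neighborhood that is bi-Lipschitz homeomorphic to the open unit ball of $T_pX$, by a map sending $p$ to the vertex.
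\end{cor}

\begin{cor}
\label{C:FOUR}
Every tangent cone of a four-dimensional Alexandrov space is bi-Lipschitz homeomorphic to $\RR^4/\Gamma$, where the finite group $\Gamma\subset\mathrm{O}(4)$ either acts freely on $\sphere^3$ or is generated by $\mathrm{diag}(1,-1,-1,-1)$. The constant depends only on a lower bound for the density.
\end{cor}

By (A1) and (A5), the class $\cA(D,v)$ contains finitely many homeomorphism types, so Corollary~\ref{C:FIN} follows from parts (1) and (2) of Theorem~\ref{T:STAB}. For Corollary~\ref{C:CONE}, note that $p$ is a manifold point exactly when the vertex of $T_pX$ is. Theorem~\ref{T:CHART} therefore gives charts at these two points that send them to the vertex of the same model cone, and small balls about the vertex of $T_pX$ are homothetic to the unit ball. Corollary~\ref{C:FOUR} is obtained by applying Theorem~\ref{T:PC} to the space of directions and extending the resulting map radially.

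\end{document}
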